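# Puig's finiteness conjecture for blocks of finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Puig's conjecture: for every prime $\ell$ and every finite $\ell$-group $D$, the blocks of finite groups with defect group $D$ have only finitely many source algebras. Donovan's conjecture is a consequence. The proof uses the classification of finite simple groups.

## 1. Introduction

Fix a prime $\ell$, and put $k=\overline{\mathbb F}_\ell$ and $\mathcal O=W(k)$. Let $b$ be a block of a finite group $\Gamma$, with defect group $D$. A *source idempotent* is a primitive idempotent $i\in(\mathcal O\Gamma b)^D$ with $\mathrm{Br}_D(i)\ne0$. The interior $D$-algebra $i\mathcal O\Gamma i$ is a *source algebra* of $b$. It is Morita equivalent to the block, and it also determines the vertices and sources of the modules in the block.

**Theorem A.** *For every finite $\ell$-group $D$, only finitely many isomorphism classes of interior $D$-algebras occur as source algebras of blocks of finite groups with defect group $D$.*

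By extension of scalars, the same holds over every algebraically closed field of characteristic $\ell$, and over every complete discrete valuation ring with such a residue field.

**Corollary B.** *Among the blocks with defect group $D$:*

1. *there are finitely many Morita equivalence classes, over $k$ and over $\mathcal O$ (Donovan's conjecture);*
2. *only finitely many modules for subgroups of $D$ occur as sources of simple modules (Feit's conjecture for a fixed defect group);*
3. *the indecomposable trivial source modules over $k$ have bounded composition length.*

**Previous results.** Eaton and Livesey [EL1] introduced strong Frobenius numbers and proved Donovan's conjecture for abelian $2$-groups of rank at most $4$ or order at most $64$. It was later proved for all abelian $2$-groups [EL2, EEL] and for quaternion groups [EEKLS], among other cases. Two recent preprints of OpenAI [OA] present a proof of Donovan's conjecture in general, over $k$ and over $\mathcal O$. They concern Morita classes, which do not determine source algebras.

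To my knowledge, Theorem A was known only for cyclic groups [Li1] and the Klein four group [CEKL]. It was also known for restricted classes of blocks: those of $\ell$-solvable and symmetric groups (Puig), those of alternating groups and double covers (Kessar), certain unipotent blocks of classical groups (Hiss and Kessar), principal tame blocks, and blocks of maximal defect with dihedral defect groups. See [KLTY] for the last result and a survey.

**What is new.** Theorem A and parts 2 and 3 of Corollary B are new. We do not use [OA], so we also obtain an independent proof of part 1. In particular, the strong Frobenius numbers of [EL1] are bounded in terms of the defect group. Theorem 5.1 extends to all primes a torsion theorem that Salminen [Sa] proved for $\ell\ge5$.

**Method.** Source algebras are rigid, so it suffices to bound their ranks (§2). No rationality argument is needed. The main new step (§3) attaches to an *arbitrary* $\ell$-group of automorphisms of a reductive group a variety whose cohomology controls the trivial source modules with that vertex. This settles groups of Lie type of bounded rank. Sections 4–7 remove the bound on the rank, and §8 passes from quasisimple groups to all finite groups.

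**Conventions.** "Bounded" means bounded in terms of $\ell$, the defect, the order of the operator group $Q$, and any further parameters named. We write $X\mid Y$ if $X$ is isomorphic to a direct summand of $Y$. A PIM is a projective indecomposable module, and $P_S$ is the PIM with head $S$.

For standard block theory see [Th, Li2]. A block of defect $d$ has at most $\ell^{2d}$ irreducible characters. If $Y$ is an indecomposable trivial source module, its Brauer quotient $Y(R)$ has a nonzero projective summand exactly when $R$ is a vertex. In that case $Y(R)$ is a PIM and determines $Y$. In particular, a block has boundedly many indecomposable trivial source modules.

## 2. Reduction to a numerical bound

The following statement is due to Puig (see [Th, §38]). We include a proof.

**Proposition 2.1.** *There are finitely many source algebras with given defect group $D$ and given rank.*

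*Proof.* A source algebra $A$ is a permutation $\mathcal OD$-bimodule, so we may fix its bimodule structure. The multiplication map $A\otimes_{\mathcal OD}A\to A$ splits as a map of $A$-bimodules, because the multiplication map $\mathcal O\Gamma i\otimes_{\mathcal OD}i\mathcal O\Gamma\to\mathcal O\Gamma b$ splits. So there is an $A$-central element $\sum x_r\otimes y_r$ with $\sum x_ry_r=1$.

First work over $k$. The associative bimodule maps $A\otimes_{kD}A\to A$ form an affine scheme of finite type, on which the group of bimodule automorphisms acts. A tangent vector at the given product is a bimodule map $f$ satisfying
$$a f(a',a'')-f(aa',a'')+f(a,a'a'')-f(a,a')a''=0.$$
Put $g(a)=\sum x_rf(y_r,a)$. Then $g$ is a $kD$-bimodule endomorphism, and
$$f(a,a')=a\,g(a')-g(aa')+g(a)\,a'.$$
Thus the orbit map is surjective on tangent spaces, and the orbit is open. There are only finitely many open orbits, and unital products in one orbit give isomorphic interior algebras.

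Now suppose that two products over $\mathcal O$ lift the given one and agree modulo $\ell^n$. Modulo $\ell^{n+1}$, their difference is $\ell^nf$ with $f$ as above. The map $g$ lifts, because endomorphisms of permutation modules lift. Transport by $1\pm\ell^ng$ makes the products agree modulo $\ell^{n+1}$. By completeness they are isomorphic. ∎

Let an $\ell$-group $Q$ act on a finite group $N$. For a block $b$ of $N$, put
$$\beta(b,Q)=\max\{\chi(j):\ \chi\in\mathrm{Irr}(b),\ j\text{ a primitive idempotent of }(\mathcal ON)^Q\}.$$
Here $\chi(j)$ is the multiplicity of $\chi$ in $\mathcal ONj$, which is an indecomposable trivial source module for $N\rtimes Q$. Call a class of blocks **small** if, on that class, $\beta(b,Q)$ is bounded in terms of $|Q|$. Since
$$\operatorname{rank} i\mathcal O\Gamma i=\sum_{\chi\in\mathrm{Irr}(b)}\chi(i)^2,$$
a bound on $\beta(b,D)$ bounds the rank of the source algebra.

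We use two principles repeatedly.

* Given an orthogonal decomposition of $1$ in $(\mathcal ON)^Q$, every primitive idempotent is conjugate to a summand of one of its terms.
* Call a primitive $j$ *local* if $\mathrm{Br}_Q(j)\neq0$. Every primitive $j$ is an orthogonal sum of at most $|Q|$ idempotents that are local for subgroups of $Q$ [Th, §23]. So in proving smallness we may assume that $j$ is local. Then $j$ lies in a single block, which is $Q$-stable, and $\mathcal ONj$ has vertex $Q$.

**Lemma 2.2.**

(a) *Inflating $\chi$ from a $Q$-equivariant quotient does not decrease $\max_j\chi(j)$.*

(b) *Let $Q$ act on $H$ and stabilise $N\trianglelefteq H$. Suppose that the constituents of $\chi|_N$, for some $\chi\in\mathrm{Irr}(H)$, have multiplicity at most $a$, and lie in blocks $c$ of defect at most $d$ with $\beta(c,Q)\le\beta$. Then $\chi(j)\le a|Q|\ell^{2d}\beta$ for every primitive $j\in(\mathcal OH)^Q$.*

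(c) *If $Q$ permutes the factors of $N_1\times\dots\times N_t$, with stabilisers $Q_r$, then $\beta(\bigotimes b_r,Q)\le|Q|\prod\beta(b_r,Q_r)$.*

*Proof.* Apply the first principle. For (a), use the image of a primitive decomposition of $1$. For (b), use a primitive decomposition in $(\mathcal ON)^Q$; each term lies in one $Q$-orbit of blocks. For (c), choose primitive decompositions in the algebras $(\mathcal ON_r)^{Q_r}$ that are permuted by $Q$, and use the $Q$-orbit sums of their tensor products. ∎

## 3. Reductive groups of bounded dimension

Let $G$ be a connected reductive group over $\overline{\mathbb F}_p$, where $p\ne\ell$, with a Steinberg endomorphism $F$. In this section bounds may depend on $\dim G$, but not on $p$ or $F$. For a closed subgroup $A$, put
$$Y(A)=\{g\in G:\ g^{-1}F(g)\in A\}.$$
Let $LV$ be a parabolic subgroup with unipotent radical $V$ and $F$-stable Levi complement $L$. Then $Y(V)$ is an affine space bundle over a Deligne–Lusztig variety. The dimension of that variety, and the degree on $Y(V)$ corresponding to its middle cohomology, are
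$$m(V)=\dim V-\dim(V\cap FV),\qquad n(V)=\dim V+\dim(V\cap FV).$$
Write $\mathcal R_V=R\Gamma_c(Y(V),k)\otimes^{\mathbf L}_{kL^F}-$. For a Borel subgroup we write $TU$ in place of $LV$, and we let $K_U$ be the minimal complex of projective $kG^F$-modules representing $R\Gamma_c(Y(U),k)$.

We use the following known results.

**(G1)** [Ri; BDR, §2] If a finite group acts on a quasi-projective variety $Y$, then $R\Gamma_c(Y)$ is represented by a complex $G\Gamma_c(Y)$ of trivial source modules in degrees $0,\dots,2\dim Y$, whose vertices fix points of $Y$. For an $\ell$-subgroup $R$, the Brauer quotient $G\Gamma_c(Y)(R)$ is homotopy equivalent to $G\Gamma_c(Y^R,k)$.

**(G2)** [BR, §8] Every PIM occurs in some $K_U$. Define its *level* to be the least $m(U)$ for which it occurs. A PIM of level $m(U)$ can occur in $K_U$ only in degree $n(U)$.

**(G3)** If an $\ell$-group $R$ acts algebraically on $G$, then $C_G(R)^\circ$ is reductive [BDR, §3], and $C_G(R)$ has boundedly many components. The second assertion follows from Smith's inequality $\dim H_c^*(G^R,k)\le\dim H_c^*(G,k)$ and the Bruhat decomposition.

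**Lemma 3.1.** *Let $\eta$ be a one-dimensional $kL^F$-module that is trivial on $[L,L]^F$. Then $K_U\otimes_{kG^F}\mathcal R_V(\eta)$ has cohomology of bounded total dimension. Here $K_U$ is made a complex of right modules by inversion.*

*Proof.* We refine the proof of the orthogonality relations in [DL]. The complex is $R\Gamma_c(\Sigma)\otimes^{\mathbf L}_{kL^F}\eta$, where
$$\Sigma=G^F\backslash(Y(U)\times Y(V))=\{(u,v,x)\in U\times V\times G:\ uF(x)=xv\}.$$
Put $U_1=F^{-1}U$ and $V_1=F^{-1}V$. Stratify $\Sigma$ by the boundedly many conditions $x\in U_1nLV_1$, where $n^{-1}Tn\le L$. After passing to an affine space bundle over the stratum, we may write $x=u_1zv_1$ with $z\in nL$. Substitute
$$u'=uF(u_1),\quad y=F(z)z^{-1},\quad v_2=zv_1z^{-1},\quad v_3=zvF(v_1)^{-1}z^{-1}.$$
The equation becomes $u'y=u_1v_2v_3$. The group $L^F$ now acts only on $z$, and $z\mapsto y$ is an $L^F$-torsor over $F(n)Ln^{-1}$.

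Put $P'=nLVn^{-1}$, and consider the $T$-fixed points $o=P'$ and $o'=F(n)n^{-1}P'$ of $G/P'$. The quotient by $L^F$ is
$$\Xi=\{(u',u_1,v_2)\in U\times U_1\times nV_1n^{-1}:\ u_1v_2\,o=u'o'\}.$$
The local system on $\Xi$ defined by $\eta$ is the pullback of a rank one Kummer system on the torus $L/[L,L]$.

Stratify $\Xi$ by the $U_1$-orbit $\Omega$ containing $v_2o$. Each stratum is the product of an affine space with
$$(nV_1n^{-1}o\cap\Omega)\times(Uo'\cap\Omega).$$
Each factor is an intersection of orbits of two Borel subgroups. Such an intersection is built, by boundedly many open–closed decompositions, from varieties $\mathbb A^a\times\mathbb G_m^c$. For the full flag variety this is the Deodhar–Curtis decomposition [Cu]. The case of $G/P'$ follows by lifting one of the two orbits isomorphically to the full flag variety.

On each resulting piece $\mathbb A^a\times\mathbb G_m^c$ of $\Xi$, our local system is Kummer. Its compactly supported cohomology therefore has dimension at most $2^c$. ∎

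**Lemma 3.2.** *Let $C$ be a complex of modules for a finite group over $k$, with no direct summand $P\xrightarrow{\sim}P$ where $P\neq0$ is projective. The multiplicity of $P_S$ as a summand of $C^i$ is at most $[H^i(C):S]+[C^{i+1}:S]$. It is also at most $[H^i(C):S]+[C^{i-1}:S]$.*

*Proof.* If $P_S^a\mid C^i$, the hypothesis forces the composite $C^{i-1}\to P_S^a\to S^a$ to vanish. So $S^a$ is a quotient of $C^i/dC^{i-1}$, which gives the first bound. The second is dual. ∎

**Proposition 3.3.** *For a block $b$ of $G^F$, the following are bounded:*

(a) *$|T^F|_\ell$, whenever $K_U$ contains a PIM of $b$ of level $m(U)$;*

(b) *the Cartan invariants of $b$;*

(c) *the length of $H^*(b\,\mathcal R_V(\eta))$, for $V$ and $\eta$ as in Lemma 3.1.*

*Proof.* Let $P_S$ be a PIM of $b$ of level $m(U)$ occurring in $K_U$. Choose a character $\theta$ of the $\ell'$-part of $T^F$ such that $P_S$ occurs in the minimal complex $K$ representing $b\,\mathcal R_U(kT^Fe_\theta)$.

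By (G2), the Euler characteristic $\sum a_\chi\chi$ of $K$ is nonzero. The integer $a_\chi$ is the degree of the part of ${}^*R_T^G(\chi)$ lying over $\theta$. It is bounded, by the disjointness and orthogonality theorems of [DL]. If $d$ is the defect of $b$, then $\ell^d$ times the reduction of $\chi$ is virtually projective. Deligne–Lusztig restriction preserves this property, so $|T^F|_\ell$ divides $\ell^da_\chi$. This proves (a).

By (G2), $P_S$ also has nonzero coefficient in the Euler characteristic of $K_U$. That virtual character is rational, hence self-dual. It follows that $P_S$ and $P_{S^*}$ have the same level.

We now show, by induction on the level of $P_S$, that its character has bounded norm and that $[H^*(\mathcal R_V\eta):S]$ is bounded. This gives (b) and (c), as the level is at most $\dim G$.

By (a), $K$ is an iterated extension of boundedly many copies of $b\,\mathcal R_U(\theta)$. So simple modules of lower level have bounded multiplicity in $H^*(K)$. Outside degree $n(U)$, only PIMs of lower level occur in $K$. Apply Lemma 3.2 successively from both ends of $K$. It shows that every $K^i$ with $i\ne n(U)$ has boundedly many summands. The Euler characteristic now bounds the norm of the character of $K^{n(U)}$, and hence that of $P_S$.

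Finally, $K\otimes_{kG^F}\mathcal R_V\eta$ has bounded cohomology by Lemma 3.1. For simple $S'$, the cohomology of $P_{S'}\otimes_{kG^F}\mathcal R_V\eta$ has dimension $[H^*(\mathcal R_V\eta):S'^*]$. By induction, the terms of $K$ outside degree $n(U)$ make a bounded contribution. Hence so does $K^{n(U)}$, and $[H^*(\mathcal R_V\eta):S^*]$ is bounded. Duality preserves level and defect, so the induction is complete. ∎

Let an $\ell$-group $Q$ act on $G$ by algebraic automorphisms commuting with $F$, and put $H=G^F\rtimes Q$. Call an indecomposable trivial source $kH$-module *admissible* if its vertices meet $G^F$ trivially.

**Theorem 3.4.** *An admissible module lying over blocks of $G^F$ of defect at most $d$ has length bounded in terms of $\dim G$, $d$ and $|Q|$.*

*Proof.* We use induction on $|Q|$, for all $G$ and $d$ simultaneously. Proposition 3.3 is the case $Q=1$.

An admissible module with vertex $R$ is a summand of a module induced from an admissible module of $G^F\rtimes R$. So it has bounded length if $|R|<|Q|$. It remains to treat a module $X$ whose vertex is a complement to $G^F$. We may assume that this vertex is $Q$. Then $X$ lies over a $Q$-stable block $b$, which is also a block of $H$ of bounded defect.

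For $R\le H$ with $R\cap G^F=1$, put $C_R=(C_G(R)^\circ)^F$. By (G3), this is a normal subgroup of bounded index in $N_H(R)$. The Brauer quotients at $R$ of modules in $b$ lie over boundedly many blocks of $C_R$, all of bounded defect.

*Step 1. If $X'$ is admissible in $b$ and $R\ne1$, then $X'(R)$ has bounded length.*

An indecomposable summand of $X'(R)$ has a vertex $R'/R$ of order less than $|Q|$. It has bounded length by the induction hypothesis, applied to $R'/R$ acting on $C_G(R)^\circ$.

We bound the number of summands by descending induction on $|R|$. At most one is projective. The others have boundedly many possible vertices $R'/R\ne1$, up to conjugacy. Each summand with vertex $R'/R$ contributes a nonzero $kC_{R'}$-summand to $X'(R')$, whose length is already bounded.

*Step 2. Construction of a complex.*

The PIM $X(Q)$ is a summand of the module induced from some PIM $P$ of $C_Q$. Choose $P$ of least level, and call this the level of $X$. We use a second induction, on this level, for all complements to $G^F$ simultaneously.

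Choose $T$, $U$ and $\theta$ in $C_G(Q)^\circ$ for $P$, as in the proof of Proposition 3.3. In particular $|T^F|_\ell$ is bounded. Choose a cocharacter $\lambda$ of $T$ that defines $U$ and satisfies $C_G(\lambda)=C_G(T)=:M$. It defines a $Q$-stable parabolic subgroup $MV$ of $G$, with $C_V(Q)=U$. Put
$$M'=[M,M]\,[Z(M)^\circ,Q].$$
This is a connected reductive group, stable under $F$ and $Q$. We have $M=M'T$, the intersection $M'\cap T$ is finite, and $C_M(Q)^\circ=T$. Hence $C_{M'}(Q)$ is finite, and its order is bounded by (G3).

The group $H$ acts on $Y=Y(M'V)$ by $(h,x)\cdot g=h\,x(g)$. This commutes with right multiplication by $T^F$. Let $C$ be the complex of $kH$-modules obtained from
$$b\,G\Gamma_c(Y,k)\,e_\theta$$
by removing contractible summands. Its terms are sums of admissible modules and lie in a bounded range of degrees.

*Step 3. The fixed point varieties.*

Suppose that $R\le H$ fixes $g\in Y$. Then $R=gR_0g^{-1}$ in $G\rtimes Q$, where $R_0$ is the image of $R$ in $Q$. The fixed points of $R$ on $G$ form the coset $gC_G(R_0)$. Put
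$$G_0=C_G(R_0)^\circ,\quad M_0=C_M(R_0)^\circ,\quad M_0'=C_{M'}(R_0)^\circ,\quad V_0=C_V(R_0).$$
Then $M_0V_0$ is the parabolic subgroup of $G_0$ defined by $\lambda$, and $M_0=M_0'T$.

Since $F$ fixes $R$ pointwise, $g^{-1}F(g)$ centralises $R_0$. So $g^{-1}F(g)\in aV_0$ for some $a\in C_{M'}(R_0)$. By Lang's theorem we may move $g$ within $gG_0$ so that $g^{-1}F(g)=a$. Put $F'=\mathrm{ad}(a)\circ F$. By (G3), $Y^R$ is a disjoint union of boundedly many open and closed pieces of the form
$$g\cdot\{c\in G_0:\ c^{-1}F'(c)\in M_0'V_0\}.\tag{1}$$
Conjugation by $g$ identifies $G_0^{F'}$ with $C_R$, and $F'=F$ on $T$.

By Lang's theorem in $M_0$, the variety (1) is isomorphic to $Y(V_0)\times_{M_0^{F'}}(M_0^{F'}M_0')$, where $Y(V_0)$ is formed in $(G_0,F')$. So the $\theta$-part of its cohomology complex is
$$\mathcal R_{V_0}\big(R\Gamma_c(M_0^{F'}M_0',k)\,e_\theta\big).$$
The components of $M_0^{F'}M_0'$ are copies of $M_0'$. The $\ell'$-part of $T^F$ has at most $|T^F|_\ell\,|T\cap M'|$ orbits on them. Hence the argument of $\mathcal R_{V_0}$ has cohomology of bounded dimension. The group $M_0'^{F'}\supseteq[M_0,M_0]^{F'}$ acts trivially on this cohomology, since its action extends to the connected group $M_0'$. By Proposition 3.3(c) and (G1),
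$$H^*(C(R))\text{ has bounded length for every }R,\text{ including }R=1.\tag{2}$$

Now let $R$ be a complement. Then $R_0=Q$, $M_0'=1$ and $V_0=U$. Also $F'(U)=F(U)$, because $a$ centralises $T$. So all the pieces (1) are varieties $Y(U)$, with the same numbers $m(U)$ and $n(U)$. The group $C_{G^F}(R)/C_R$ permutes the components of $gC_G(Q)$ freely. Therefore $C(R)$ is, up to homotopy, a summand of a sum of complexes induced from complexes $K_U$ of $C_R$.

For any $R$, the complex $C(R)$ satisfies the hypothesis of Lemma 3.2. Indeed, a map between indecomposable trivial source modules with vertex $R$ is an isomorphism if its Brauer quotient at $R$ is one. For a complement $R$, it follows that $C(R)$ is a minimal complex of projectives. Using (G2), and the piece with $g=1$ for $R=Q$, we obtain two facts.

* Outside degree $n(U)$, the summands of terms of $C$ whose vertex is a complement have lower level than $X$.
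* $X(Q)$ occurs in $C(Q)$, so $X$ occurs in $C$.

*Step 4. Conclusion.*

For $R\neq1$, the terms of $C$ have boundedly many summands with vertex $R$. To see this, use descending induction on $|R|$. The summands with larger vertex contribute a bounded length to $C(R)$, by Step 1. Those with vertex $R$ correspond to the projective summands of $C(R)$. Lemma 3.2 and (2) bound the number of the latter, starting from the top degree.

Thus $C$ has boundedly many nonprojective summands. Outside degree $n(U)$, each has bounded length by one of the two induction hypotheses. The PIMs of $H$ in $b$ also have bounded length. Apply Lemma 3.2 and (2) to $C$ from both ends. This bounds the length of $C^i$ for all $i\ne n(U)$. The Euler characteristic then bounds the length of $C^{n(U)}$, and hence that of $X$. ∎

Field automorphisms are covered by restriction of scalars.

**Lemma 3.5.** *Let $N=G_0^{F_0}$ be quasisimple, with $G_0$ simple and simply connected, and let $Q\le\mathrm{Aut}(N)$. There are $r\le|Q|$, a Steinberg endomorphism $F$ of $G=G_0^r$, and an algebraic action of $Q$ on $G$ commuting with $F$, such that $G^F\cong N$ equivariantly. The simple factors of $G$ all have the same stabiliser $Q_0$.*

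*Proof.* By [GLS, 1.15.7 and 2.5.4], $Q=\hat Q/\langle F_0\rangle$ for a group $\hat Q$ of abstract automorphisms of $G_0$ centralising $F_0$. The algebraic automorphisms in $\hat Q$ form a finite normal subgroup $Q_0$. The quotient $\hat Q/Q_0$ is infinite cyclic, generated by an endomorphism $\phi$, and $F_0\in Q_0\phi^r$ for some $r\le |Q|$. Put
$$G=\{f:\hat Q\to G_0\mid f(\alpha y)=\alpha(f(y))\text{ for }\alpha\in Q_0,\ \ f(yF_0)=f(y)\}\cong G_0^r.$$
Let $Q$ act by right translation, and define $(Ff)(y)=\phi(f(\phi^{-1}y))$. Then $F^r$ acts as $F_0$ on values. The $F$-fixed functions are those of the form $y\mapsto y(g)$ with $g\in N$. ∎

**Corollary 3.6.** *The blocks of bounded defect of the groups $G_0^{F_0}$, with $G_0$ simple and simply connected of bounded rank and of characteristic different from $\ell$, form a small class.*

*Proof.* All but finitely many of these groups are quasisimple. Apply Lemma 3.5, and then Theorem 3.4 to $kG^Fj$. ∎

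## 4. Jordan decomposition with operators

Let $T$ be an $F$-stable maximal torus and $\theta$ an $\ell'$-character of $T^F$. Regard $\theta$ as a character of the cocharacter lattice, and put $\Phi_\theta=\{\alpha:\theta(\alpha^\vee)=1\}$.

Let $L\supseteq T$ be an $F$-stable Levi subgroup, and let $e\in Z(\mathcal OL^F)$ be the Broué–Michel idempotent of the rational series of $(T,\theta)$. We call $e$ *regular in $G$* if $\Phi_\theta$ consists of roots of $L$. We call $e$ and its blocks *isolated* if the roots of $L$ in $\Phi_\theta$ span the same rational space as all the roots of $L$.

**Lemma 4.1.** *Let $F$ be a Frobenius endomorphism and let $e$ be regular in $G$. Then $R\Gamma_c(Y(V),\mathcal O)e$ is concentrated in degree $n(V)$. Its cohomology $M$ is a progenerator for the corresponding series of $G^F$. The character of the bimodule $M$ is multiplicity-free, and blocks $b$, $c$ with $bMc\ne0$ have the same defect.*

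*Proof.* Take a regular embedding $G\subseteq\tilde G$, with corresponding Levi subgroup $\tilde L$. By [BR, Théorème B′], the complex induced to $\tilde G^F$ is concentrated in degree $n(V)$. There it is a sum of Morita bimodules, one for each series of $\tilde L^F$ above $e$. The left module $M$ is stable under $\tilde L^F$, so it is a progenerator.

Let $\tilde\psi$ and $\tilde\chi$ correspond under one of these equivalences. Then $M$ sends $\tilde\psi|_{L^F}$ to $\tilde\chi|_{G^F}$. Both restrictions are multiplicity-free, by Lusztig's theorem [CE2, 15.11]. So the character of $M$ is multiplicity-free.

The correspondence $\tilde\psi\mapsto\tilde\chi$ preserves blocks and defects. It also commutes with multiplication by characters of $\tilde G^F/G^F$ of $\ell$-power order. So the numbers of constituents of the two restrictions have the same $\ell$-part, and the constituents have the same defect. Taking maxima over blocks gives the last assertion. ∎

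We also need an observation of Bouc [Bo]:

$(*)$ *A bounded complex of trivial source modules, all of whose Brauer quotients have cohomology only in degree $0$, is homotopy equivalent to a trivial source module in degree $0$.*

Indeed, if the top degree is positive, the last differential is surjective on every Brauer quotient, and hence splits. The dual argument treats negative degrees.

**Proposition 4.2.** *In Lemma 3.5, let $Q$ be an $\ell$-group. Suppose that $G_0$ has type $A$, or is classical of rank at least $5$, or has type $E_6$ with $\ell$ odd. Let $j\in(\mathcal OG^F)^Q$ be local. Then there are*

* *a $Q$-stable parabolic subgroup $LV$, with $L$ stable under $F$ and $Q$;*
* *a $Q$-stable isolated series idempotent $e$ of $L^F$ that is regular in $G$;*
* *an endo-permutation $\mathcal OQ$-lattice $E$, of rank bounded in terms of $|Q|$ alone, whose class in the Dade group is torsion;*

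*such that $\mathcal OG^Fj\mid M\otimes_{\mathcal O}E$ as $G^F\rtimes Q$-modules, where $M$ is as in Lemma 4.1.*

*Proof.* Put $X=\mathcal OG^Fj$. The module $X(Q)$ is a summand of the module induced from a PIM of $(C_G(Q)^\circ)^F$. Let $(T_Q,\theta_Q)$ represent the series of that PIM.

We use the construction of [BDR, §4]. Taking successive centralisers along a chief series of $Q$ extends $T_Q$ to a maximal torus $T$ of $G$, stable under $F$ and $Q$. It extends $\theta_Q$ to a $Q$-invariant $\ell'$-character $\theta$ of $T^F$. Let $\Psi$ be the set of roots in the rational span of $\Phi_\theta$. Let $L$ be the Levi subgroup with roots $\Psi$, and let $e$ be the idempotent of $(T,\theta)$ in $L^F$. Then $e$ is isolated and regular in $G$.

By [BDR, Proposition 4.11 and Theorem 4.14], for each $R\le Q$ the element $\mathrm{Br}_R(e)$ is a sum of series idempotents of $(C_L(R)^\circ)^F$ that are regular in $C_G(R)^\circ$. For $R=Q$, the series of $(T_Q,\theta_Q)$ is among them.

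*The parabolic subgroup.* We need a $Q$-fixed cocharacter with centraliser $L$. It exists provided that
$$\textstyle\sum_{x\in Q}x\alpha^\vee\in\mathbb Q\Psi^\vee\quad\text{implies}\quad\alpha\in\Psi.$$
If $\ell=2$, then $\Phi_\theta=\Psi$, because connected centralisers of semisimple elements of odd order in classical types are Levi subgroups. A sum of coroots lying in $\mathbb Q\Psi^\vee$ lies in $\mathbb Z\Psi^\vee$. So $\theta(\alpha^\vee)^{|Q|}=1$, and $\alpha\in\Psi$.

If $\ell$ is odd, then $Q_0$ acts by inner automorphisms, so it acts on $T$ through the Weyl group. Its image lies in the pointwise stabiliser of its fixed space. That stabiliser is generated by the reflections whose coroots have $Q_0$-sum zero, and $\theta$ kills these coroots. Hence $Q_0$ acts through the Weyl group of $L$. The component of $\sum_x x\alpha^\vee$ in the simple factor containing $\alpha$ is therefore congruent to $|Q_0|\alpha^\vee$ modulo $\mathbb Q\Psi^\vee$. The implication follows.

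*Brauer quotients.* Put $C=G\Gamma_c(Y(V),\mathcal O)e$, a complex for $G^F\rtimes Q$. The groups $C_V(R)$ are connected. By Lang's theorem, every subgroup fixing a point of $Y(V)$ is therefore $G^F$-conjugate to a subgroup $R\le Q$. Moreover, $Y(V)^R$ is induced from the variety $Y(C_V(R))$ of $C_G(R)^\circ$.

By Lemma 4.1, $C(R)$ has cohomology only in degree $\nu(R)=n(C_V(R))$, and $X(Q)$ is a summand of the cohomology of $C(Q)$. Also $\nu(R)=\dim\rho^R$, where $\rho$ is a complex representation of $Q$ lifting $\mathrm{Lie}(V)\oplus\mathrm{Lie}(V\cap FV)$.

*The twist.* Say that a complex of permutation $\mathcal OQ$-modules *has type $f$* if its Brauer quotient at each $R$ has nonzero homology exactly in degree $f(R)$. Types add under tensor products and change sign under duals. For $Q'<Q$, the complex $\mathcal O[Q/Q']\to\mathcal O$ has type $1$ on the subgroups conjugate into $Q'$, and type $0$ elsewhere. These complexes and the shifts therefore realise every integer function on the conjugacy classes of subgroups.

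Write $\rho=\rho_0\oplus2\rho_1$ with $\rho_0$ multiplicity-free. For each of the finitely many possible $\rho_0$, fix a complex $E_0$ of type $R\mapsto\dim\rho_0^R$, and let $E$ be its homology. Let $S(\rho_1)$ be the reduced chain complex of an equivariant triangulation of the representation sphere of $\rho_1$. It has type $R\mapsto2\dim\rho_1^R$, and its homology is the trivial module $\mathcal O$.

By $(*)$, the complex $C\otimes E_0\otimes S(\rho_1)$ is homotopy equivalent to $M\otimes E$, which is thus a trivial source module. Its Brauer quotient at $Q$ has $X(Q)$ as a summand. Hence $X\mid M\otimes E$.

Finally, apply $(*)$ to $E_0\otimes E_0^*$ and to $E_0^{\otimes2}\otimes S(\rho_0)^*$. This shows that $E$ is an endo-permutation lattice whose class has order at most $2$. ∎

We will also use the following facts [CE2, Chapter 21; FS].

**(P)** Let $N$ be a simply connected group of classical type in characteristic different from $\ell$. If $\ell=2$, or if $N=\mathrm{SL}_n^\epsilon(q)$ and $\ell\mid q-\epsilon$, then the only isolated block of $N$ is the principal block.

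## 5. Blocks of defect zero

Let $b$ be a $Q$-stable block of defect zero of a finite group $N$, with $\mathrm{Br}_Q(b)\ne0$. Then $kNb=\mathrm{End}_k(S)$ for an endo-permutation $kQ$-module $S$. This defines a class $[S]$ in the Dade group of $Q$.

**Theorem 5.1.** *The class $[S]$ is torsion.*

*Proof.* Suppose first that $\ell=2$. Modulo torsion, the Dade group is detected on Klein four sections [Da; BT, Theorem 1.6]. A Brauer quotient of $kNb$ is again a block algebra of defect zero. So we may assume that $Q$ is a Klein four group. Then $b$ is a block of $N\rtimes Q$ with defect group $Q$ and one simple module. By [CEKL] its source algebra over $k$ is $kQ$, so $[S]=0$.

Now let $\ell$ be odd. We use induction on $|N:Z(N)|$; the reduction to quasisimple groups follows [Sa]. Factoring out the kernel of $S$, we may assume that $Z(N)$ is a cyclic $\ell'$-group centralised by $Q$. We may also assume that $N$ is nonabelian. Choose a $Q$-stable normal subgroup $K$ that is minimal subject to $K>Z(N)$.

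*Case $K<N$.* Some $Q$-stable block $c$ of $K$ satisfies $\mathrm{Br}_Q(bc)\neq0$. Passing to the stabiliser of $c$ replaces $kNb$ by a corner with the same class. So we may assume that $c$ is $N$-stable. Then $kNc=kKc\otimes A$, where $A$ is a twisted group algebra of $N/K$.

Consider the elements $nu^{-1}$, where $n\in N$ and $u\in kKc$ is a matrix of determinant $1$ inducing the same automorphism of $kKc$ as $n$. They span $A$ and form a finite $Q$-stable central $\ell'$-extension of $N/K$. Hence $[S]$ is the sum of two classes to which induction applies.

*Case $K=N$, with $A=N/Z(N)$ an elementary abelian $r$-group.* Here $r\ne\ell$, and $kNb$ is a twisted group algebra of $A$ with nondegenerate commutator form. The standard bilinear form on $\mathbb F_r^4$ has a totally isotropic plane $I$. The subgroup $A\otimes I$ of $A^4$ spans a $Q$-stable maximal commutative semisimple subalgebra of $\mathrm{End}(S^{\otimes4})$. So $S^{\otimes4}$ is a permutation module.

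*The remaining case.* Now $N/Z(N)$ is a product of nonabelian simple groups permuted transitively by $Q$, and $kNb$ is tensor induced from one component. Tensor induction is a homomorphism of Dade groups [BT]. So we may assume that $N$ is quasisimple and that $Q$ acts faithfully. Since $b$ has defect zero and $\mathrm{Br}_Q(b)\ne0$, the group $Q$ embeds in $\mathrm{Out}(N)$.

Cyclic groups have finite Dade groups, so assume that $Q$ is not cyclic. By [GLS, 2.5.12], $N$ has one of the following types:

* $D_4(q)$, with $\ell=3$;
* $A_{n-1}^\epsilon(q)$, with $\ell\mid(n,q-\epsilon)$;
* $E_6^\epsilon(q)$, with $\ell=3$ dividing $q-\epsilon$.

In each case $q$ is an $\ell$-th power, so the Schur multiplier is not exceptional.

In type $D_4$, some element of $Q$ involves triality, which forces $Z(N)=1$. All elements of $\mathrm P\Omega_8^+(q)$ are real [TZ]. Hence $S$ is self-dual, as is its unique extension to $N\rtimes Q$. So $2[S]=0$.

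In the other two cases write $N=G^F/Z_0$, with $G$ as in Lemma 3.5. The block of $G^F$ above $b$ has central defect group. Choose a local $j\in(\mathcal OG^F)^Q$ such that $jS$ has a summand with vertex $Q$, and apply Proposition 4.2.

We claim that $L\ne G$. In type $A$ this follows from (P). In type $E_6$, an isolated $3$-block contains a character in a series $\mathcal E(G^F,s)$, where $s=1$ or $s$ has centraliser of type $A_5^\epsilon A_1$. Every unipotent character of these centralisers has $3$-defect at least $2$. For $A_5^\epsilon$, this follows from the hook formula. For $E_6(q)$, the codegree of a noncuspidal unipotent character is divisible by $(q-1)^2$, and that of a cuspidal one by $(q^2+q+1)^3$. For ${}^2E_6(q)$, replace $q$ by $-q$. Our block has defect $1$, so the claim follows.

Applying $\mathrm{Hom}_{G^F}(-,S)$ gives
$$jS\mid E^*\otimes\mathrm{Hom}_{G^F}(M,S).$$
By Lemma 4.1, the last factor is a sum of simple modules in distinct blocks of defect zero of $L^F/Z_0$. These blocks are permuted by $Q$, and only the fixed ones can contribute summands with vertex $Q$. Hence $[S]=[S']-[E]$ for the simple module $S'$ of one fixed block. By induction, $[S']$ is torsion. ∎

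The Dade group is finitely generated [Pu], so its torsion subgroup is finite. If $j\in\mathcal ONb$ is local, then $jS$ is the unique indecomposable representative of $[S]$. We obtain:

**Corollary 5.2.** *The blocks of defect zero of all finite groups form a small class.* ∎

## 6. Isolated blocks of classical groups

**Proposition 6.1.** *Let $\ell$ be odd. Consider the simply connected groups $N$ of classical type in characteristic different from $\ell$, excluding $\mathrm{SL}_n^\epsilon(q)$ with $\ell\mid q-\epsilon$. Their isolated blocks of bounded defect form a small class.*

The proof uses runner exchanges, as in the work of Scopes and of Hiss and Kessar [HK]. The number of exchanges is unbounded, so we cannot afford to lose a constant factor at each one. We avoid that loss by using Gelfand–Graev idempotents.

### 6.1. Preparation

By Corollary 3.6 we may assume that the rank is large. The centre of $N$ is an $\ell'$-group, and a Sylow $\ell$-subgroup of $\mathrm{Out}(N)$ is generated by a field automorphism. So we may assume that $Q\le N\langle\phi\rangle$ and $NQ=N\langle\phi\rangle$, where $\phi$ is a standard field automorphism of $\ell$-power order.

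Write $N=[G,G]^F$, where $G$ has connected centre and is chosen as follows. In type $A$, take $G^F=\mathrm{GL}_n^\epsilon(q)$. Otherwise take $G=(G_1\times T_1)/Z(G_1)$, where $G_1$ is a symplectic or general spin group and $T_1$ is its standard torus. In characteristic $2$ we treat type $B$ as type $C$.

The natural representation of $G_1$ extends to $G$, with $T_1$ acting by scalars through the highest weight. Hence, in all cases, the standard Levi subgroup attached to an isotropic $m$-space splits:
$$L^F=\mathrm{GL}_m(q')\times G'^F.$$
Here $q'=q^2$ for unitary groups, and $q'=q$ otherwise. The group $G'$ has connected centre and a simply connected derived group of the same classical type, and its Levi subgroups split in the same way.

For each of these groups, $G^F=H\times Z$. Here $Z$ is the Sylow $\ell$-subgroup of the centre, and $H/[G,G]^F$ is an $\ell'$-group.

Let $j_0\in(\mathcal ON)^Q$ be local. Then $\mathcal ONj_0$ is a summand of the restriction of $\mathcal OHj$, for some local $j\in(\mathcal OH)^Q$. The block of $j$ covers that of $j_0$ and has the same defect $d$. Restriction of characters from $H$ to $N$ is multiplicity-free. So it suffices to bound $\chi(j)$ for $\chi\in\mathrm{Irr}(H)$.

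The idempotent $j$ remains primitive in $(\mathcal OG^F)^Q$. Its block $b$ belongs to an isolated semisimple $\ell'$-element $s$ of the dual group. The characters of $b$ in $\mathcal E(G^F,s)$ are trivial on $Z$ and form a basic set [GH].

It suffices to bound $\chi(j)$ on this basic set. Indeed, the inner products over $\ell$-regular elements of characters in our block of $H$ lie in the finite set $\ell^{-d}\mathbb Z\cap[-1,1]$. By Cramer's rule, the reduction of each character has bounded coordinates in the basic set. The number $\chi(j)$ depends linearly on that reduction.

**Lemma 6.2.** *Let $K\le G^F$ be $\phi$-stable, and let $f\in(\mathcal OG^F)^{K\langle\phi\rangle}$ be an idempotent. Suppose that $|G^F:K|\,\chi_0(f)/\chi_0(1)$ is an $\ell$-adic unit for some $\chi_0\in\mathrm{Irr}(b)$. After conjugating $(Q,j)$ by $G^F$, we have $Q\le K\langle\phi\rangle$, and there is a local $j'\in(\mathcal OK)^Q$ such that $\chi(j)\le\chi(fj')$ for all $\chi$.*

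*Proof.* The hypothesis says that $\mathrm{Tr}_{K\langle\phi\rangle}^{G^F\langle\phi\rangle}(f)$ is invertible on the block $b$. Let $\pi$ be the map from $(\mathcal OG^F)^Q$ onto its simple quotient belonging to $j$. Since $j$ is local, $\pi$ kills traces from proper subgroups of $Q$. By Mackey's formula we may conjugate so that $Q\le K\langle\phi\rangle$ and $\pi(f)\ne0$. Then $\pi(fj')\ne0$ for some primitive $j'\in(\mathcal OK)^Q$, which must be local. So $j$ is conjugate to a summand of $fj'$. ∎

### 6.2. Labels

In type $A$, the element $s$ is central. In the other types, its centraliser has at most two classical factors, corresponding to the eigenspaces of $s$. They are defined over $\mathbb F_u$ with $u=q$, unless $F$ exchanges them. In that case they form one factor with $u=q^2$. In type $A$ put $u=q'$.

By Jordan decomposition, a character in $\mathcal E(G^F,s)$ has a partition or symbol as its *label* at each factor. We view a label as a configuration of beads, with all sufficiently low positions occupied and all sufficiently high ones empty. Define two downward moves on positions as follows. Orders are taken modulo $\ell$.

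| Case | Positions | Step | Slide |
|---|---|---|---|
| $\mathrm{GL}$, with $q$ of order $e$ | $x\in\mathbb Z$ | $x-1$ | $x-e$ |
| $\mathrm{GU}$, with $-q$ of order $e$ | $x\in\mathbb Z$ | $x-2$ | $x-e$ |
| Symbols, $u$ of odd order $e$ | $(x,r)\in\mathbb Z\times\mathbb Z/2$ | $(x-1,r)$ | $(x-e,r)$ |
| Symbols, $u$ of order $2e$ | $(x,r)\in\mathbb Z\times\mathbb Z/2$ | $(x-1,r)$ | $(x-e,r+1)$ |

*Rows* are the orbits of the step, and *runners* are the orbits of the slide. Sliding beads down as far as possible gives the *core* $\kappa$. The number of slides is the *weight* $w$.

A symbol $\Lambda$ and the symbol $\bar\Lambda$ with its rows exchanged give the same label. If $\Lambda=\bar\Lambda$, it is *degenerate* and labels two characters of equal degree (one character in rank $0$).

We use the following standard results.

**(L1)** [FS; CE1] The characters in $\mathcal E(G^F,s)$ with given cores are those of one block. The only exception is that the two choices for a degenerate label of weight $0$ lie in different blocks.

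**(L2)** [GM, Chapter 4] By the hook formula, the defect of a character is $v_\ell|Z|$ plus a positive contribution from each pair consisting of a bead and a lower empty position on the same runner. For fixed $q$ and $u$, the contribution depends only on the distance between them. In particular, our weights are bounded.

**(L3)** Splitting off $\mathrm{GL}_t(u)$ from a factor of the centraliser determines a Levi subgroup $L$ as above, with $s=(s_1,s')$. Jordan decomposition commutes with Harish-Chandra restriction [GM, §4.7], which is computed in the relative Weyl groups. By Pieri's rule, the part of the restriction lying over the Steinberg character of $\mathrm{GL}_t(u)$ is obtained by moving $t$ distinct beads one step each, in all ways that give a configuration. In this rule a degenerate symbol stands for the sum of its two characters.

The idempotents used below are specified by the class of $(s_1,s')$ and by cores. They are $\phi$-stable, for the following reason. The automorphism $\phi$ fixes $b$ and preserves partitions and symbols. So it can alter these data only by exchanging the two eigenspaces, or the two families of maximal isotropic subspaces of an eigenspace. Since $\phi$ has odd order, it does neither.

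We write $e_V$ for the averaging idempotent of the finite unipotent radical belonging to $L$, and $e_{s_1}$ for the series idempotent of $\mathrm{GL}_m(q')$.

### 6.3. Slides preserve the rows

For each factor, let $t$ be the number of steps in $w$ slides, and split off $\mathrm{GL}_t(u)$. Doing this for all factors at once gives a Levi subgroup $L$ with $m$ bounded. Let $c$ be the sum of the blocks of $G'^F$ in the series $s'$ whose labels are the cores. These blocks have defect zero modulo the centre. Put $K=L^F$ and $f=e_Ve_{s_1}c$.

Choose $\chi_0\in\mathrm{Irr}(b)$ as follows. In each core, take a row whose associated partition has the largest size, and raise its highest bead by $t$ steps. By the branching rule, the part of the restriction of $\chi_0$ cut out by $f$ corresponds to the trivial characters of the groups $\mathrm{GL}_t(u)$, together with the cores. It consists of one, two or four characters of equal degree. By the hook formula, they have the same defect as $\chi_0$. So Lemma 6.2 applies.

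For any $\chi$ in the basic set of $b$, the part cut out by $f$ has boundedly many constituents, counted with multiplicity, because $t$ is bounded. Their $\mathrm{GL}_m(q')$-components lie in blocks of defect at most $\sum v_\ell|\mathrm{GL}_t(u)|\le d$. Corollary 3.6 and Lemma 2.2(b) control this factor, and Corollary 5.2 controls $G'^F$. By Lemma 2.2(c), $\chi(fj')$ is bounded, and hence so is $\chi(j)$.

### 6.4. Slides exchange the rows

The number of runners is at least $2$ and less than $\ell$. The step permutes them cyclically. Number them so that it takes runner $a$ to runner $a-1$. For symbols, exchanging the rows takes runner $a$ to runner $a+e$.

Define the *gap* $g_a$ to be the number of beads on runner $a$ whose image under the step is empty, minus the number of empty positions on it whose image is a bead. Gaps depend only on the core, and $\sum_a g_a=-2$. So if all gaps are bounded above, the core has bounded rank.

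Suppose that a factor has large rank. Choose $i$ with $g=g_i\ge2w+2$. Let $\Lambda$ be a configuration with core $\kappa$ and weight $w$. No empty position on runner $i$ has a bead as its image. So exactly $g$ beads on runner $i$ have empty images. Moving them interchanges runners $i$ and $i-1$, and gives a configuration $\Lambda'$ with core $\kappa'$.

The map $\Lambda\mapsto\Lambda'$ is a bijection between the configurations of weight $w$ with cores $\kappa$ and $\kappa'$. It preserves defects, by (L2). The rank drops by $g$, which is at most a constant times the square root of the rank. So the new factor still has large rank.

**Lemma 6.3.** *Suppose that $\kappa$ is not degenerate. Let $\Lambda''$ be obtained from $\Lambda$ by moving $g$ distinct beads one step each. If $\Lambda''$ has core $\kappa'$, or is a symbol with core $\bar\kappa'$, then $\Lambda''=\Lambda'$.*

*Proof.* Let $n_a$ be the number of beads moved from runner $a$. The core determines the vector $(n_a)$ up to adding a constant, and $\sum n_a=g$. If the core is $\kappa'$, it follows that only beads on runner $i$ move. So $\Lambda''=\Lambda'$.

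Suppose that the core is $\bar\kappa'$. Adding the bead counts on runners $a$ and $a+e$, and arguing in the same way, shows that only beads on runners $i$ and $i+e$ move. Put $n=n_i$, so that $n_{i+e}=g-n$.

Assume first that $e\ge2$. Comparing the gaps at $i$ of $\Lambda''$ and $\bar\kappa'$ gives $g_{i+e}=g-2n$. Moving $h$ beads across a gap $\gamma$ changes the weight by $h(\gamma-h)$, as one sees by comparing the two cores. The moves from runner $i+e$ can be performed on their own. They give a configuration of weight
$$w+(g-n)\big((g-2n)-(g-n)\big)=w-n(g-n).$$
This is nonnegative, so $n=0$ or $n=g$. If $n=0$, the bead counts give $\kappa=\bar\kappa$, which is excluded. If $n=g$, then $\Lambda''=\Lambda'$.

Now let $e=1$. The gap of $\bar\kappa'$ at $i$ is $g-2$, so $n_i-n_{i+1}=1$. Hence $n_{i+1}=(g-1)/2>w$. But every moved bead is higher than some empty position of $\Lambda$, and at most $w$ beads on runner $i+1$ have this property. This is a contradiction. ∎

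If $\kappa$ is degenerate, then $g_{i+e}=g$, which forces $e\ge2$. In this case we make the exchanges at $i$ and $i+e$ simultaneously, moving $2g$ beads. The new core $\kappa'$ is again degenerate. The first paragraph of the preceding proof shows that the resulting $\Lambda'$ is the only configuration with core $\kappa'$ obtained by moving $2g$ distinct beads one step each.

Split off $\mathrm{GL}_t(u)$, where $t=g$ or $2g$ respectively. Put
$$K=G'^F,\qquad f=e_V\,e_\psi\,e_{s_1}\,c.$$
Here $e_\psi$ is the idempotent of a $\phi$-stable regular character of the upper unitriangular subgroup of $\mathrm{GL}_m(q')$. The idempotent $c$ is the sum of the blocks in the series $s'$ with the new cores.

The Gelfand–Graev character contains exactly one character of $\mathcal E(\mathrm{GL}_m(q'),s_1)$, with multiplicity one. It is the one corresponding to the Steinberg character. By (L3) and Lemma 6.3, $f$ therefore sends the character labelled $\Lambda$ to the character labelled $\Lambda'$. If both labels are degenerate, then by symmetry each of the two characters of $\Lambda$ is sent to a single character of $\Lambda'$.

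So $f$ sends each character in the basic set to an irreducible character of the same defect, with one exception. When $\kappa$ is nondegenerate and $\kappa'$ is degenerate, the image may be the sum of two characters of equal degree and of that defect. In all cases Lemma 6.2 applies, since $\ell$ is odd. It gives
$$\max_\chi\chi(j)\le\varepsilon\max_{\chi'}\chi'(j'),$$
where the maxima are over the basic sets. Here $\varepsilon=2$ in the exceptional case, and $\varepsilon=1$ otherwise.

A degenerate core stays degenerate. So the exception occurs at most once for each of the at most two factors. Iterating, we reach a group of bounded semisimple rank and a block of bounded defect modulo the centre, with a total loss of at most a factor $4$. Corollary 3.6 and Lemma 2.2(b) complete the proof of Proposition 6.1. ∎

## 7. Quasisimple groups

**Theorem 7.1.** *The blocks of bounded defect of quasisimple groups form a small class.*

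*Proof.* Let $N$ be quasisimple. We may ignore finitely many groups, including the sporadic groups and the exceptional covers.

*Alternating groups.* By Lemma 2.2(a) we may take $N=2.\mathfrak A_n$. Put $\Gamma=N$ if $\ell$ is odd, and $\Gamma=2.\mathfrak S_n$ if $\ell=2$. Then $Q$ acts by inner automorphisms of $\Gamma$. A local $j\in(\mathcal ON)^Q$ remains primitive in $(\mathcal O\Gamma)^Q$, by Green's theorem. So it is conjugate to a summand of a source idempotent $i$ of a block $b$ of $\Gamma$ of bounded defect. It suffices to bound $\chi(i)$.

A defect group $D$ maps onto a Sylow $\ell$-subgroup of some $\mathfrak S_{\ell w}$ (see [Ca] for spin blocks). So it moves a bounded number $m$ of points. For large $n$, the subgroup $A=2.\mathfrak A_{n-m}$ on the remaining points is perfect. Hence it centralises $D$, and it is normal in $C_\Gamma(D)$.

Choose a primitive idempotent $f\in\mathcal OA$ with $\mathrm{Br}_D(bf)\ne0$. We may take $i$ to be a summand of $bf$. The blocks of $C_\Gamma(D)$ in $\mathrm{Br}_D(b)$ have defect group $Z(D)$. So the block of $f$ has central defect group, and the character of $\mathcal OAf$ has at most two constituents, counted with multiplicity. The ordinary and spin branching rules bound the multiplicities in $\chi|_A$ in terms of $m$. Thus $\chi(i)\le\chi(f)$ is bounded.

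*Defining characteristic.* Every block has defect zero or full defect [CE2, 6.18]. Only finitely many of these groups have a Sylow $\ell$-subgroup of bounded order. Apply Corollary 5.2.

*Other characteristics.* Write $N=G^F/Z_0$, with $G$ simply connected. If the rank is bounded, then so is $|Z_0|$, and Corollary 3.6 applies. So let $N$ be classical of large rank. We must bound $\chi(j)$, where $j\in(\mathcal OG^F)^Q$ is local and $\chi$ is inflated from a block of $N$ of bounded defect.

Apply Lemma 3.5 and Proposition 4.2. By the Krull–Schmidt theorem, $\mathcal OG^Fj\mid Mf\otimes E$ for some primitive $f\in(\mathcal OL^F)^Q$. By Lemma 4.1,
$$\chi(j)\le\operatorname{rank}(E)\sum_\psi\psi(f),$$
where $\psi$ runs over distinct characters of $L^F/Z_0$ in blocks of bounded defect. As $f$ lies in one $Q$-orbit of blocks, boundedly many terms are nonzero.

Each $\psi$ has multiplicity-free restriction to $[L,L]^F$, by Lusztig's theorem. This group is a direct product of simply connected classical groups $N_r$, permuted by $Q$. By Lemma 2.2(b), it remains to bound $\beta$ for a covered block $\bigotimes b_r$. We may assume that this block is $Q$-stable. Each $b_r$ is isolated, and the product has bounded defect modulo the centre.

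For a factor to which (P) applies, $b_r$ is principal and $\ell$ divides $|N_r/Z(N_r)|$. So there are boundedly many such factors, and their ranks and centres are bounded. All other factors have centres of order prime to $\ell$. Hence $\bigotimes b_r$ has bounded defect.

Corollary 5.2 applies to the product of all the factors of defect zero. There are boundedly many other factors, and each is covered by Corollary 3.6 or Proposition 6.1. Lemma 2.2(c) finishes the proof. ∎

## 8. Proof of Theorem A

Let $B$ be a block of a finite group $\Gamma$, with defect group $D$ and source algebra $A$. By Proposition 2.1, it suffices to bound the rank of $A$. The group-theoretic reduction follows the pattern of [Kü, Dü], keeping track of sources.

### Step 1. Removing normal subgroups of central defect

Say that $B$ *reduces to* a block $B'$, with defect group $D$ and source algebra $A'$, if there is an isomorphism of $D$-algebras
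$$A\cong u\,(\mathrm{End}_{\mathcal O}(E)\otimes A')\,u.$$
Here $u$ is a $D$-fixed idempotent, and $E$ is an endo-permutation lattice whose class over $k$ is torsion. This relation is transitive.

The idempotent $u$ is primitive and local, so we may replace $E$ by an indecomposable summand with vertex $D$. The torsion subgroup of the Dade group is finite. Hence $\operatorname{rank}A\le c(D)\operatorname{rank}A'$, where $c(D)$ does not depend on the number of reductions.

If $B$ covers a non-stable block of a normal subgroup, pass to its Fong–Reynolds correspondent. This preserves the source algebra and decreases $|\Gamma:Z(\Gamma)O_\ell(\Gamma)|$. So assume that all covered blocks are stable.

Suppose that $B$ covers a block $b$ of $N\trianglelefteq\Gamma$ with defect group $Z\le Z(N)$, where $N\not\le Z(\Gamma)O_\ell(\Gamma)$. Enlarge $N$ to contain $O_{\ell'}(Z(\Gamma))$. The block $b$ is nilpotent.

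The Külshammer–Puig theorem [KP, 1.8 and 1.12] provides an $\ell$-subgroup $P\le\Gamma$, a local idempotent $i\in(\mathcal ONb)^P$, and a group $\bar\Gamma$ with Sylow subgroup $P$, such that $Z\trianglelefteq\bar\Gamma$ and $\bar\Gamma/Z\cong\Gamma/N$. It gives compatible isomorphisms of $P$-algebras
$$i\mathcal O\Gamma i\cong\mathrm{End}(E)\otimes\mathcal O_\alpha\bar\Gamma,\qquad i\mathcal ONi\cong\mathrm{End}(E)\otimes\mathcal OZ.$$
Here $E$ is an endo-permutation lattice with vertex $P$. The twisted group algebra $\mathcal O_\alpha\bar\Gamma$ is a direct factor of the group algebra of a central $\ell'$-extension $\Gamma'$ of $\bar\Gamma$.

Reduce the second isomorphism modulo the radical. It exhibits $\mathrm{End}(k\otimes E)$ as a corner of a block of defect zero of $N/Z$. So the class of $E$ is torsion, by Theorem 5.1.

The first isomorphism makes $B$ Morita equivalent to a block $B'$ of $\Gamma'$. Take a defect group $D'\le P$ of $B'$, a source idempotent $i'$, and a local idempotent $v\in\mathrm{End}(E)^{D'}$. Then $\mathrm{Br}_{D'}(v\otimes i')\ne0$, and $|D'|=|D|$ by Morita invariance. So $D'$ is a defect group of $B$, and $v\otimes i'$ contains a source idempotent of $B$. Thus $B$ reduces to $B'$.

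This reduction also decreases $|\Gamma:Z(\Gamma)O_\ell(\Gamma)|$. We may therefore assume the following.

* Every block of a normal subgroup covered by $B$ is $\Gamma$-stable.
* A normal subgroup whose covered block has central defect group lies in $Z(\Gamma)O_\ell(\Gamma)$.

For $N\trianglelefteq\Gamma$, write $b_N$ for the covered block, and let $D$ act on $N$ by conjugation.

### Step 2. The generalised Fitting subgroup

The group $O_{\ell'}(\Gamma)$ is central, and $O_\ell(\Gamma)\le D$. No component has a covered block with central defect group, since the product of such components would be normal. Hence the number of components is bounded.

The group $F^*=F^*(\Gamma)$ is a $D$-equivariant quotient of the direct product of $O_{\ell'}(\Gamma)$, $O_\ell(\Gamma)$ and the components. By Theorem 7.1 and Lemma 2.2, $\beta(b_{F^*},D)$ is bounded.

Let $\Gamma_0$ be the kernel of the action of $\Gamma$ on $O_\ell(\Gamma)$ and on the set of components, and put $\Gamma_1=\Gamma_0F^*$. Then $|\Gamma:\Gamma_1|$ is bounded. The group $\Gamma_1/F^*$ is solvable, because $C_\Gamma(F^*)\le F^*$ and outer automorphism groups of simple groups are solvable.

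Take a series of normal subgroups of $\Gamma$ from $F^*$ to $\Gamma_1$ whose factors are alternately $\ell$-groups and $\ell'$-groups. All covered blocks are stable, so each $\ell$-factor multiplies the order of the defect group by its own order. Hence the series has bounded length, and its $\ell$-factors have bounded order.

Lemma 2.2(b) carries a bound on $\beta$ across any extension of bounded index. Only the $\ell'$-factors remain.

### Step 3. Extensions of index prime to $\ell$

Let $N\le H$ be normal subgroups of $\Gamma$ with $H/N$ an $\ell'$-group. Put $b=b_N$, and suppose that $\beta(b,D)$ is bounded. Following Dade, let $H_0\trianglelefteq\Gamma$ consist of the elements of $H$ that induce inner automorphisms of $\mathcal ONb$.

The bimodules $\mathcal ONbh$, for $h\in H/H_0$, are pairwise non-isomorphic indecomposable trivial source modules. They lie in one block of $N\times N$, of bounded defect. So $|H:H_0|$ is bounded, and it suffices to treat $H_0$.

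The homogeneous units of the $H_0/N$-graded algebra $\mathcal OH_0b$ that centralise $\mathcal ONb$ form a central extension of $H_0/N$ by
$$Z(\mathcal ONb)^\times=k^\times\times(1+J),$$
where $J$ is the radical of the centre. The group $1+J$ is uniquely divisible by integers prime to $\ell$. So the extension splits uniquely modulo $k^\times$. This gives a $D$-stable twisted group algebra $A_0$ of $H_0/N$ with
$$\mathcal OH_0b=\mathcal ONb\otimes_{\mathcal O}A_0.$$
In the resulting $k^\times$-extension of $H_0/N$, take the elements of determinant $1$ on $A_0$. They form a finite $D$-stable $\ell'$-group $N_0$ spanning $A_0$. So $\mathcal OH_0b$ is a $D$-equivariant quotient of $\mathcal ONb\otimes\mathcal ON_0$. Corollary 5.2 and the arguments of Lemma 2.2(a) and (c) bound $\beta(b_{H_0},D)$.

It follows that $\beta(B,D)$ is bounded in terms of $|D|$. Hence so is the rank of $A$, and Proposition 2.1 proves Theorem A. ∎

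*Proof of Corollary B.* A block is Morita equivalent to its source algebra $A$. Each simple module has a source that is a summand of the restriction of the corresponding $A$-module to a subgroup of $D$. Each indecomposable trivial source module corresponds to a summand of $A\otimes_{\mathcal OR}k$ for some $R\le D$. See [Li2, Chapter 6] for these facts. All three statements now follow from Theorem A. ∎
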